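\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\DeclareMathOperator{\mad}{mad}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\val}{val}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\title{Correspondence-critical graphs have asymptotic\\ minimum average degree $k-\Theta(1/k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f_{DP}(n,k)$ be the least number of edges in a correspondence $k$-critical (DP-critical) graph on $n$ vertices, and let $g_{DP}(k)=\liminf_{n\to\infty}\frac2n f_{DP}(n,k)-k+1$. Bradshaw recently proved that $g_{DP}(k)\ge\frac1{28}$. We prove that $g_{DP}(k)\ge1-C/k$ for an absolute constant $C$, which is best possible apart from the value of $C$. The same lower bound holds for list-critical graphs. We also show that every $d$-colorable graph with maximum average degree at most $d+1-C/d$ is correspondence $d$-colorable.

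In the other direction, we show that $g_{DP}(k)<\frac{k-3}{k-1}$ for every $k\ge4$. Hence the Kostochka--Yancey bound fails for correspondence coloring for every $k\ge4$, but the loss in average degree is only $O(1/k)$.
\end{abstract}
\maketitle

\section{Introduction}
In this paper \emph{graphs} are simple, while \emph{multigraphs} are loopless and may have parallel edges.

\subsection{Background: Proper coloring}
A graph is \emph{$k$-critical} if it is not $(k-1)$-colorable and all of its proper subgraphs are. Let $f(n,k)$ be the least number of edges in an $n$-vertex $k$-critical graph. Such a graph has minimum degree at least $k-1$, and
\[
g(k)=\liminf_{n\to\infty}\tfrac2n f(n,k)-k+1
\]
measures how far its average degree must exceed this trivial bound. The study of $f(n,k)$ goes back to Dirac \cite{Dirac}, and Gallai \cite{Gallai} proved that $g(k)\ge\frac{k-3}{k^2-3}$. Kostochka and Yancey obtained a bound that matches the construction of Haj\'os \cite{Hajos}, so that $g(k)=1-\frac2{k-1}$.

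\begin{theorem}[\cite{KY}]\label{thm:KY}
If $k\ge4$ and $G$ is an $n$-vertex $k$-critical graph, then $2|E(G)|\ge\left(k-\frac2{k-1}\right)n-\frac{k(k-3)}{k-1}$.
\end{theorem}

\subsection{Background: List coloring and correspondence coloring}
A \emph{$d$-fold cover} of a multigraph gives each vertex a list of $d$ colors and gives each edge a matching between the lists of its endpoints. A \emph{coloring} picks a color from each list so that no edge matches two chosen colors. The multigraph is \emph{correspondence $d$-colorable} if every $d$-fold cover has a coloring. This notion, also called \emph{DP-coloring}, is due to Dvo\v r\'ak and Postle \cite{DP}. List coloring is the case in which every edge matches equal colors. We define \emph{list $k$-critical} and \emph{correspondence $k$-critical} graphs, and the functions $f_\ell,g_\ell$ and $f_{DP},g_{DP}$, exactly as for proper coloring.

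A series of papers, from Kostochka and Stiebitz \cite{KS} to Rabern \cite{Rabern}, gave lower bounds of order $1/k$ for $g_\ell(k)$. Bradshaw, Choi, Kostochka, and Xu \cite{BCKX,BCKX2} improved these bounds and extended them to $g_{DP}(k)$; in particular, they proved that $g_{DP}(4)\ge\frac15$. Bradshaw then found a lower bound that does not tend to $0$.

\begin{theorem}[\cite{Bradshaw}]\label{thm:B}
Both $g_\ell(k)$ and $g_{DP}(k)$ are at least $\frac1{28}$ for $k\ge4$, and at least $\frac1{24}$ for $k\ge352$.
\end{theorem}

It is suggested in \cite{Bradshaw} that both functions tend to $1$. Related results exclude large cliques. Kelly and Postle \cite{KP} bound the density of list-critical graphs with clique number at most $k-\log^{10}k$, and Dvo\v r\'ak, Kang, and Mik\v san\'ik \cite{DKM} prove the correspondence version of the Borodin--Kostochka conjecture for large maximum degree.

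\subsection{Our results}
Our main theorem recovers Theorem \ref{thm:KY} up to the constant in the term of order $1/k$.

\begin{theorem}\label{thm:intro}
There is an absolute constant $C$ such that for all $k\ge4$, every $n$-vertex graph $G$ that is correspondence $k$-critical or list $k$-critical satisfies
\[
2|E(G)|\ge\left(k-\frac Ck\right)n-k .
\]
\end{theorem}

The proof also shows that in sparse graphs, the only obstruction to correspondence coloring is the chromatic number. We write $\mad(G)$ for the maximum average degree of a subgraph of $G$.

\begin{theorem}\label{thm:mad}
There is an absolute constant $C$ such that for all $d\ge3$, every $d$-colorable graph $G$ with $\mad(G)\le d+1-C/d$ is correspondence $d$-colorable. For each $d\ge3$, this is false with $C=2$.
\end{theorem}

It is natural to ask whether Theorem \ref{thm:KY} itself holds for correspondence coloring, at least for large $k$. It does not.

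\begin{theorem}\label{thm:upper}
Let $k\ge4$ and $r=\left\lceil2\sqrt{\lfloor k/2\rfloor}\,\right\rceil-2$. Then
\[
g_{DP}(k)\le\frac{(k-3)r}{(k-1)r+2}<g(k).
\]
\end{theorem}

\begin{corollary}
We have $1-\frac Ck\le g_{DP}(k)\le1-\frac2{k-1}-(\sqrt2+o(1))k^{-3/2}$. In particular, $g_{DP}(k)=1-\Theta(1/k)$.
\end{corollary}

For $k=4$, Theorem \ref{thm:upper} gives the known value $g_{DP}(4)=\frac15$ (see \cite{Bradshaw,BCKX2}). We conjecture that its first inequality is an equality for every $k$. We do not prove this: our constant $C$ is very large, and the coefficient of $1/k$ in $g_{DP}(k)$ remains undetermined.

\subsection{Our approach}
We use the potential method of \cite{KY}. As in \cite{BCKX,Bradshaw}, we allow parallel edges and short lists, and we remove a large clique by adding edges between its outside neighbors. At the density that we consider, the new edges may create an ordinary $k$-critical subgraph, for which the inductive bound is false. We handle this difficulty with two potential functions.

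The first potential is used only for multigraphs that have a proper $(k-1)$-coloring, and this coloring tells us which edges are safe to add. This suffices to exclude a few configurations of low-degree vertices (Section \ref{sec:low}). The second potential remembers the degree that each vertex had in the original multigraph. For this potential, $K_k$ is the only subgraph that we must avoid creating, and so we can remove cliques of size as small as $k-k^{0.9}$ (Section \ref{sec:large}). A counting argument and the local lemma finish the proof (Section \ref{sec:discharging}).

Several standard ideas appear along the way. Saving a color by coloring a neighbor that has more options is the basic operation of weak degeneracy \cite{BL}. Creating repeated colors in sparse neighborhoods and then coloring greedily follows \cite{Reed,KP,DKM}.

\subsection{Preliminaries}
In a multigraph $G$, we write $\|S\|$ for the number of edges of $G[S]$, write $\|S,T\|$ for the number of edges between disjoint sets $S$ and $T$, and let $\overline S=V(G)\setminus S$. We abbreviate $\{v\}$ to $v$. A \emph{clique} is a set of pairwise adjacent vertices, and a \emph{non-edge} is a pair of distinct nonadjacent vertices. We let $[d]=\{1,\dots,d\}$ and $x^+=\max\{x,0\}$.

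We need three tools; see \cite{MR} for the first two. By the Chernoff bound, a sum $Y$ of independent variables with values in $[0,M]$ satisfies $\Pr(Y\ge T)\le e^{-T/(6M)}$ for $T\ge2\mathbb EY$, and $\Pr(Y\le\frac12\mathbb EY)\le e^{-\mathbb EY/(8M)}$. By the local lemma, events of probability at most $1/(4\Delta)$, each mutually independent of all but $\Delta$ others, can all be avoided. By a theorem of Haxell \cite{Haxell}, if the vertices of a graph of maximum degree at most $\Delta$ are partitioned into nonempty classes of size at least $2\Delta$, then some independent set meets every class.

\section{The potential functions}
\subsection{Setup}
Let $\Lambda=10^8$, and choose integers $s,\eta,\lambda,\kappa,d$ in this order, each sufficiently large in terms of its predecessors. Until Section \ref{sec:density}, constants hidden in $O(\cdot)$ may depend on $\Lambda,s,\eta,\lambda$, but \emph{not on $\kappa$ or $d$}. The notation $o(\cdot)$ refers to $d\to\infty$.

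An \emph{instance} consists of a multigraph $G$, a list $L(v)\subseteq[d]$ for each vertex, a bijection between the $d$ colors at $u$ and the $d$ colors at $v$ for each edge $uv$, and positive integer \emph{weights} $a(v)$ such that
\[
\|u,v\|\le a(u)a(v)\quad\text{for all distinct }u,v.
\]
One may think of $v$ as the result of merging $a(v)$ vertices of a simple graph. Colorings are defined as before, and we denote the instance by $G$. We say that $G$ is \emph{minimal} if it has no coloring but $G[S]$ has a coloring for every $S\subsetneq V(G)$. The term \emph{$d$-colorable} always refers to ordinary proper coloring. Define
\[
\delta(v)=d-|L(v)|,\qquad \omega(v)=1-\frac\kappa d-\eta(a(v)-1),\qquad
\rho(S)=\sum_{v\in S}\bigl(d-2\delta(v)+\omega(v)\bigr)-2\|S\|.
\]
Our lower bounds follow from the next statement.

\begin{theorem}\label{thm:main}
If an instance $G$ is $d$-colorable but has no coloring, then $\rho(S)\le-\eta-2$ for some nonempty $S\subseteq V(G)$.
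\end{theorem}

\subsection{A second potential}
An \emph{excess function} assigns to each vertex an integer $\epsilon(v)\ge(\deg(v)-|L(v)|)^+$. We write $\gamma(v)=|L(v)|+\epsilon(v)-\deg(v)\ge0$, and we define
\[
\sigma(S)=\sum_{v\in S}\bigl(d-2\delta(v)+2\omega(v)-\epsilon(v)\bigr)-2\|S\|.
\]

Suppose that a set $S$ has been colored. Each edge from $S$ to a vertex $v\notin S$ \emph{blocks} one color at $v$, and a color is \emph{available} at $v$ if it lies in $L(v)$ and is not blocked. The number of unavailable colors is $\delta(v)+\|v,S\|-\rep(v)$ for some $\rep(v)\ge0$. We call $\rep(v)$ the number of \emph{repeats} at $v$; it does not decrease when the coloring is extended. The number of colors available at $v$ is then
\begin{equation}\label{eq:avail}
\gamma(v)+\rep(v)+\|v,\overline S-v\|-\epsilon(v).
\end{equation}
The \emph{residual instance} on $\overline S$ has the available colors as its lists. It keeps the weights and the excess function, and its potentials $\rho',\sigma'$ satisfy
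\begin{equation}\label{eq:residual}
\rho(S\cup W)\le\rho(S)+\rho'(W),\qquad\sigma(S\cup W)\le\sigma(S)+\sigma'(W)\qquad(W\subseteq\overline S).
\end{equation}
In a minimal instance $\deg(v)\ge|L(v)|$, so $\gamma(v)\le\epsilon(v)$ and
\begin{equation}\label{eq:total}
\sigma(V(G))=\sum_v\bigl(2\omega(v)-2\epsilon(v)-\delta(v)+\gamma(v)\bigr)\le\sum_v\bigl(2\omega(v)-\epsilon(v)-\delta(v)\bigr).
\end{equation}

\begin{lemma}\label{lem:noweight1}
If $G$ is minimal and has no vertex of weight $1$, then $\sigma(V(G))\le-\sqrt d-\sum_v\left(\frac\eta4a(v)+\epsilon(v)\right)$.
\end{lemma}
\begin{proof}
Each vertex has $2\omega(v)\le-\frac\eta4a(v)-a(v)$. Also, any vertex $u$ satisfies $d\le\delta(u)+\deg(u)\le\left(\sum_v(a(v)+\delta(v))\right)^2$. Now apply \eqref{eq:total}.
\end{proof}

For $v\in A\subseteq V(G)$, let $x_A(v)=\epsilon(v)+d-|N(v)\cap A|$. A \emph{pivot} of $A$ is a vertex $v\in A$ with $\epsilon(v)=0$ that is joined to each other vertex of $A$ by exactly one edge. A set $A$ of size $d+1-m$ is \emph{exposed} if
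\begin{itemize}
\item $m\in\{0,1\}$, and $A$ has at least $20$ pivots;
\item $\sum_{v\in A}x_A(v)\le5d$; and
\item the sum of $x_A$ over any four vertices of $A$ is at most $(2-m)d-100$.
\end{itemize}
An instance with an excess function is \emph{admissible} if it has no exposed set and no clique of size $d+1$.

A vertex of weight $1$ is \emph{poor} if $\epsilon(v),\delta(v)\le2$, and it is \emph{light} if $\epsilon(v),\delta(v)\le\Lambda$. Vertices of larger weight are neither poor nor light. A clique is \emph{typical} if it has at least $d/100$ poor vertices and at most $d/10^4$ vertices that are not light. Let $D=\lceil d^{0.9}\rceil$, and let $\mu(G)$ be the minimum of $D$ and of all values $d+1-|K|$ with $K$ a typical clique. If $G$ is admissible, then $\mu(G)\ge1$. Deleting vertices and passing to a residual instance preserve admissibility and do not decrease $\mu$.

\begin{theorem}\label{thm:second}
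If $G$ is minimal and admissible and has a vertex of weight $1$, then $\sigma(V(G))\le-\lambda\mu(G)$.
\end{theorem}

Theorem \ref{thm:second} does not assume that $G$ is $d$-colorable. We prove it in Sections \ref{sec:large} and \ref{sec:discharging}.

\section{Low cliques}\label{sec:low}
Here we deduce Theorem \ref{thm:main} from Theorem \ref{thm:second}. Let $G$ be a counterexample to Theorem \ref{thm:main} with the fewest vertices. Then $G$ is minimal, and we set $\epsilon(v)=\deg(v)-|L(v)|$, so that $x_A(v)=\delta(v)+\deg(v)-|N(v)\cap A|$. Our aim is to show that $G$ is admissible.

Call a set $A$ \emph{tame} if $|A|\in\{d,d+1\}$, $A$ has at least $20$ pivots, $\sum_{v\in A}x_A(v)\le7d$, and $x_A(v)\le d-20$ for all $v\in A$.

\begin{lemma}\label{lem:greedy}
Let $A$ be tame. No coloring of $\overline A$ and at most two vertices of $A$ gives a repeat to an uncolored pivot of $A$.
\end{lemma}
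\begin{proof}
Suppose that a pivot $w$ has a repeat. Color the uncolored non-pivots in nonincreasing order of $x_A$. The $i$th of them has at most $\min\{d-20,7d/i\}+i+1$ unavailable colors, and this is less than $d$ because $i\le d-19$. By \eqref{eq:avail}, we can then color the pivots, with $w$ last. This colors $G$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:indep}
If $A$ is tame and $I\subseteq A$ is independent, then $\sum_{v\in I}(d-x_A(v))\le d$.
\end{lemma}
\begin{proof}
Color $\overline A$, and fix a pivot $w$. Each $v\in I$ has at least $d-x_A(v)$ available colors. If the inequality fails, then two vertices of $I$ can be colored so that they block the same color at $w$, contrary to Lemma \ref{lem:greedy}.
\end{proof}

\begin{lemma}\label{lem:lowclique}
No clique of size $d$ is tame.
\end{lemma}
\begin{proof}
Let $K$ be such a clique and $w$ a pivot of $K$. For $U\subseteq\overline K$ and $v\in K$, let $b_U(v)=\delta(v)+\|v,U\|$. Call $U$ \emph{cheap} if $b_U(w)\ge1$ and
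\[
\rho(U)\le2\sum_{v\in K}(b_U(v)-1)^++\eta\sum_{v\in K}(a(v)-1).
\]

We first find a cheap set. If $\delta(w)=1$, then $\emptyset$ is cheap. Otherwise $w$ has a neighbor $y\notin K$. Fix a proper $d$-coloring $\psi$ of $G$, and let $v\in K$ satisfy $\psi(v)=\psi(y)$. Then $v\ne w$, and $v$ is not adjacent to $y$. Let $\pi$ be the bijection along the path $ywv$. Form $G'$ from $G-K$ as follows. Delete from $L(y)$ each color $\alpha$ with $\pi(\alpha)\notin L(v)$. For each edge $vz$ with $z\notin K$, add an edge $yz$ whose bijection is $\pi$ followed by that of $vz$. Finally, increase $a(y)$ by $a(v)$.

Then $G'$ is an instance, and $\psi$ shows that it is $d$-colorable. A coloring $\phi$ of $G'$, together with the color $\pi(\phi(y))$ at $v$, would contradict Lemma \ref{lem:greedy}. Hence some set $U$ has potential at most $-\eta-2$ in $G'$. Since $G$ has no such set, $y\in U$. Moreover $\rho(U)\le-\eta-2+2b_U(v)+\eta a(v)$, so $U$ is cheap.

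Now let $U$ be a maximal cheap set, and suppose that $b_U(v)=0$ for some $v\in K$. Color $U$. Some color is now unavailable at $w$, and we can color $v$ so as to block that color. By Lemma \ref{lem:greedy}, this coloring does not extend to $\overline{K\cup U}$. Applying Theorem \ref{thm:main} to this smaller residual instance gives a nonempty $W\subseteq\overline{K\cup U}$ with
\[
\rho(U\cup W)\le\rho(U)+2\|v,W\|-2.
\]
Then $U\cup W$ is cheap, a contradiction. So $b_U(v)\ge1$ for all $v\in K$, and
\[
\rho(U\cup K)\le\rho(U)+2d-\kappa-\eta\sum_{v\in K}(a(v)-1)-2\sum_{v\in K}b_U(v)\le-\kappa .
\]
Thus $G$ is not a counterexample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $G$ is $d$-colorable, it has no clique of size $d+1$. Suppose that $A$ is exposed. If $|A|=d$, then $A$ is tame, and it is a clique by Lemma \ref{lem:indep}. This contradicts Lemma \ref{lem:lowclique}, so $|A|=d+1$.

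If some $u$ has $x_A(u)\ge d-20$, then $x_{A-u}$ sums to at most $d-78$ over any two vertices. So $A-u$ is tame and is a clique, and we have the same contradiction. Otherwise $A$ is tame. By Lemma \ref{lem:indep}, it contains neither two disjoint non-edges nor an independent triple. Hence its non-edges have a common endpoint $u$, and again $A-u$ is a tame clique.

Therefore $G$ is admissible. Theorem \ref{thm:second} and Lemma \ref{lem:noweight1} give $\sigma(V(G))\le-\lambda$. Since $\gamma\equiv0$,
\[
2\rho(V(G))=2\sum_v\bigl(\omega(v)-\epsilon(v)-\delta(v)\bigr)\le\sigma(V(G))\le-2(\eta+2),
\]
a contradiction.
\end{proof}

\section{Large cliques}\label{sec:large}
In this section and the next, $G$ is a counterexample to Theorem \ref{thm:second} with the fewest vertices, and $\mu=\mu(G)$. The goal of this section is to prove that $\mu=D$.

\subsection{Properties of a minimum counterexample}
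The first lemma is a version of the gap lemmas of \cite{BCKX,Bradshaw}.

\begin{lemma}\label{lem:gap}
Every nonempty $S\subseteq V(G)$ has $\sigma(S)>-\lambda\mu$. If $\overline S$ contains a vertex of weight $1$, then $\sigma(S)>0$.
\end{lemma}
\begin{proof}
If $S\ne V(G)$, color $S$. The residual instance has no coloring, so it induces a minimal instance on some set $W$. By \eqref{eq:residual}, Lemma \ref{lem:noweight1}, and the choice of $G$, we have $\sigma(S\cup W)\le\sigma(S)$. If $W$ has a vertex of weight $1$, then even $\sigma(S\cup W)\le\sigma(S)-\lambda\mu$. Replace $S$ by $S\cup W$ and repeat until $S=V(G)$. Both statements follow from $\sigma(V(G))>-\lambda\mu$.
\end{proof}

Applying Lemma \ref{lem:gap} to a single vertex shows that all degrees are at most $2d+o(d)$. For a set $A$, let $\nu(A)$ be its number of non-edges, and let $p(A)$ be the sum of $(\|u,v\|-1)^+$ over all pairs in $A$. If $|A|=d+1-m$, then
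\begin{equation}\label{eq:set}
\sigma(A)=\sum_{v\in A}\bigl(2\omega(v)+m-\epsilon(v)-2\delta(v)\bigr)+2\nu(A)-2p(A).
\end{equation}

\begin{lemma}\label{lem:crude}
Suppose that $|A|=d+1$, that $\nu(A)\le d/100$, and that a set $T$ of at most $100$ vertices meets every non-edge of $A$. Then $A\setminus T$ is a typical clique, so $\mu\le100$.
\end{lemma}
\begin{proof}
By \eqref{eq:set} and Lemma \ref{lem:gap}, $\sum_{v\in A}\bigl(\epsilon(v)+\delta(v)+2\eta(a(v)-1)\bigr)\le2.1d$. So at most $0.7d$ vertices of $A$ are not poor, and at most $2.1d/\Lambda$ are not light.
\end{proof}

A \emph{near-clique} is a set $A$ as in Lemma \ref{lem:crude} with $\nu(A)\le s$. We write $Z(A)$ for the set of endpoints of its non-edges.

\begin{lemma}\label{lem:near}
Distinct near-cliques $A$ and $A'$ are disjoint, and $\|A,Z(A')\|\le0.9d$.
\end{lemma}
\begin{proof}
Since $\mu\le100$, every set $S$ has $\sigma(S)\ge-O(1)$. Hence \eqref{eq:set} gives
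\begin{equation}\label{eq:nearsum}
\sum_{v\in A}\epsilon(v)\le2d-2\kappa+O(1).
\end{equation}
Thus $\sum_{v\in A}x_A(v)\le2d-100$, and as $A$ is not exposed, it has fewer than $20$ pivots. A vertex of $A\setminus Z(A)$ with $\epsilon(v)=0$ has degree at most $d$ and so is a pivot. Therefore all but $O(1)$ vertices of $A$ have $\epsilon(v)\ge1$, and the same holds for $A'$.

Let $j=|A\cap A'|$. If $1\le j\le d-1$, then counting the neighbors of the common vertices gives
\[
\sum_{v\in A}\epsilon(v)\ge j(d+1-j)+(d+1-j)-O(1)\ge2d-O(1),
\]
contrary to \eqref{eq:nearsum}. If $j=d$, then \eqref{eq:set} with $m=-1$ gives $\sigma(A\cup A')\le-2\kappa+O(1)$, which is also impossible. So $j=0$.

Suppose that $\|A,Z(A')\|>0.9d$. Then $\epsilon$ sums to at least $0.9d-O(1)$ over $Z(A')$. By \eqref{eq:set}, $\sigma(A')\le0.1d+O(1)$ and $\sigma(A)\le d+O(1)$. Hence $\sigma(A\cup A')\le-0.7d+O(1)$, a contradiction.
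\end{proof}

\subsection{Removing a clique}
For the rest of Section \ref{sec:large}, suppose that $\mu<D$. We choose a typical clique $K$, of size $d+1-m_0$ say. If $G$ has a near-clique, we fix one, call it $A_0$, and take $K\subseteq A_0$ with $m_0\le100$. Otherwise we take $K$ with $m_0=\mu$. In both cases,
\[
\mu\le m_0\le\max\{\mu,100\}.
\]
Let $X$ be the set of light vertices of $K$, and let $h=|K\setminus X|\le d/10^4$. Then $|X|\ge0.999d$, and $G[X]$ has no parallel edges. By \eqref{eq:set} and Lemma \ref{lem:gap}, $\sum_{v\in K}\epsilon(v)\le4m_0d$. So at most $8m_0$ vertices of $K$ have $\epsilon(v)>d/2$.

\begin{lemma}\label{lem:finish}
No partial coloring of $G$ has all of the following properties: every uncolored vertex $v$ lies in $K$ and has $\epsilon(v)\le d/2$; at most $30$ vertices of $X$ are colored; and three uncolored vertices $w_1,w_2,w_3\in X$ satisfy $\gamma(w_i)+\rep(w_i)\ge\epsilon(w_i)$, with strict inequality for $w_1$.
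\end{lemma}
\begin{proof}
Leaving $w_1,w_2,w_3$ aside, color the rest of $K\setminus X$, then the vertices of $X$ that are not poor, and then the poor ones. Finish with $w_3,w_2,w_1$. At each step \eqref{eq:avail} is positive, so we obtain a coloring of $G$.
\end{proof}

Partition $\overline X$ into \emph{groups}: each set $Z(A')$, where $A'\ne A_0$ is a near-clique, is a group, and all other groups are singletons. For a group $Z$, let $\beta(Z)$ be the least $j$ such that at least $100$ vertices $v\in X$ satisfy $\|v,Z\|\le j$. By Lemma \ref{lem:near}, the partition is well defined and $\beta(Z(A'))=0$. By the degree bound, $\beta(z)\le2$ for each singleton group.

Let $B$ be the set of vertices that form singleton groups with $\beta\ge1$, and let $t$ be the number of these with $\beta=2$. Put $A=X\cup B$ and $m=d+1-|A|$. Then $K\subseteq A$, and each vertex of $A$ is adjacent to all but at most $100$ vertices of $X$. For $v\in X$, define
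\begin{equation}\label{eq:val}
\val(v)=\gamma(v)+\sum_Z\bigl(\|v,Z\|-\beta(Z)\bigr)^+\ \ge\ \epsilon(v)+m-t-\delta(v).
\end{equation}
The inequality holds because $\gamma(v)+\deg(v)=d+\epsilon(v)-\delta(v)$ and $|X|-1+\sum_Z\beta(Z)=d-m+t$.

\begin{lemma}\label{lem:reduce}
There are no distinct $w_1,w_2,w_3\in X$ with $\epsilon(w_i)\le6$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $\val(w_i)>\epsilon(w_i)$ for each $i$;
\item[(ii)] $\gamma(w_i)+\|w_i,\overline A\|\ge\epsilon(w_i)$ for each $i$, and $w_1$ has nonadjacent neighbors $b,b'\in A\setminus\{w_2,w_3\}$ with $\epsilon(b)+\epsilon(b')<2|X|-d-300$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose otherwise. We describe a procedure that creates repeats at the $w_i$, and then build a smaller instance whose colorings make the procedure valid.

\smallskip\noindent\textbf{The procedure.}
For each $w=w_i$, choose integers $0\le j(w,Z)\le(\|w,Z\|-\beta(Z))^+$ with $\sum_Zj(w,Z)\le7$ and $\gamma(w)+\sum_Zj(w,Z)\ge\epsilon(w)$. In case (i) we make the last inequality strict, and in case (ii) we use only groups contained in $\overline A$. Whenever $j=j(w,Z)\ge1$, select $\beta(Z)+j$ edges from $w$ to $Z$, and assign to $(w,Z)$ a set of $j$ vertices $v\in X$ with $\|v,Z\|\le\beta(Z)$, called \emph{helpers} of $Z$. There are at most $21$ helpers, so we can take them to be distinct from each other and from $w_1,w_2,w_3,b,b'$. The ends in $\overline X$ of the selected edges are called \emph{centers}; there are at most $63$.

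Let $Y$ consist of the non-centers $v\in K$ with $\epsilon(v)\le d/2$, together with $b,b'$ in case (ii). Then $X\subseteq Y$, and $Y$ contains no center.

Given a coloring $\phi$ of $G-Y$, treat each group $Z$ separately and consider its helpers in turn. Suppose that $v$ is assigned to $(w,Z)$ and that $i$ helpers of $Z$ already have colors. Consider the $i+\beta(Z)+j(w,Z)$ edges at $w$ that are either selected edges to $Z$ or edges to these helpers. If they block at most $i+\beta(Z)$ colors, then they already give $j(w,Z)$ repeats, and we leave $v$ uncolored. Otherwise more than $i+\beta(Z)$ colors of $v$ are matched by $vw$ to colors that they block. We give $v$ such a color that is blocked neither by $Z$ nor by the $i$ helpers, which adds a repeat. Different groups use disjoint sets of edges at $w$, so in the end $\rep(w)\ge\sum_Zj(w,Z)$.

The color of a helper $v$ of $Z$ has the form $\pi(\phi(z))$. Here $z\in Z$ is a center, and $\pi$ is the bijection along a walk from $z$ to $v$ of length at most $42$ that starts with a selected edge and then visits only helpers and the $w_i$. The set of all such triples $(v,z,\pi)$ does not depend on $\phi$, and its size is at most an absolute constant $C_1\ge1$.

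\smallskip\noindent\textbf{The smaller instance.}
Form $G'$ from $G-Y$ by doing the following for each triple $(v,z,\pi)$, where $Z$ is the group of $z$.
\begin{itemize}
\item Delete from $L(z)$ each color $\alpha$ with $\pi(\alpha)\notin L(v)$.
\item For each edge $vu$ with $u\notin Y\cup Z$, add an edge $zu$ that forbids a conflict on $vu$ when $v$ has color $\pi(\phi(z))$.
\item For each triple $(v',z',\pi')$ with $z'\notin Z$, add an edge $zz'$ that forbids a conflict on $vv'$ between $\pi(\phi(z))$ and $\pi'(\phi(z'))$.
\end{itemize}
Increase the weight of each center by $C_1$. As helpers have weight $1$, this makes $G'$ an instance. Increase $\epsilon(u)$ by the number of edges added and colors deleted at $u$, obtaining an excess function $\epsilon'$. A helper has at most $9m_0+\Lambda+63$ edges to $\overline Y$. So the total number of added edges and deleted colors is at most $C_2m_0$, where $C_2$ depends only on $\Lambda$.

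We check that $G'$ is admissible. No value $x_{A'}(u)$ with $A'\subseteq V(G')$ has decreased, and a vertex with $\epsilon'=0$ is on no new edge. So an exposed set of $G'$ would be exposed in $G$. Suppose that $A'$ is a clique of size $d+1$ in $G'$. In $G$ it has at most $C_2m_0$ non-edges, each containing a center. Lemma \ref{lem:crude} gives $\mu\le100$, so $m_0\le100$ and $\nu(A')\le s$. Thus $A'$ is a near-clique of $G$, and $A'\ne A_0$ because $A'$ avoids $X$. Its non-edges lie within the group $Z(A')$, whereas every new edge joins two different groups. This is a contradiction.

Deleting the centers from a typical clique of $G'$ leaves a typical clique of $G$, because no center is poor in $G'$. Hence $\mu(G')\ge\max\{1,\mu-63\}\ge m_0/100$.

Suppose that $G'$ has no coloring, let $G'[W]$ be minimal, and write $\sigma'$ for the potential in $G'$. If $W$ has a vertex of weight $1$ in $G'$, then the choice of $G$ gives
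\[
\sigma(W)\le\sigma'(W)+4C_2m_0+126\eta C_1\le-\tfrac{\lambda m_0}{100}+4C_2m_0+126\eta C_1<0.
\]
Otherwise we use Lemma \ref{lem:noweight1}. At most $C_1\sum_{u\in W}a(u)+C_1^2$ new edges lie within $W$, and $O(1)$ colors were deleted. Hence
\[
\sigma(W)\le\sigma'(W)+\sum_{u\in W}\bigl(2C_1a(u)+\epsilon'(u)\bigr)+O(1)\le-\sqrt d+O(1)<0.
\]
As $W$ avoids $X$, both cases contradict Lemma \ref{lem:gap}.

\smallskip\noindent\textbf{The extension.}
So $G'$ has a coloring, and by construction the procedure extends it to a valid partial coloring of $G$. In case (i), this contradicts Lemma \ref{lem:finish}. In case (ii), by \eqref{eq:avail}, the vertices $b$ and $b'$ together have at least $2(|X|-121)-\epsilon(b)-\epsilon(b')>d$ available colors. We color them so that they block a common color at $w_1$. This adds a repeat at $w_1$, and Lemma \ref{lem:finish} is again contradicted.
\end{proof}

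\subsection{The potential of $A$}
We now show that $\sigma(A)$ is too small. By \eqref{eq:val} and Lemma \ref{lem:reduce}(i),
\begin{equation}\label{eq:stuck}
\text{at most two vertices $v\in X$ satisfy both $\epsilon(v)\le6$ and $\delta(v)<m-t$.}
\end{equation}
Since $X$ has many poor vertices, it follows that $m\le t+2$. Each vertex of $X$ has at most $m_0+\Lambda$ edges leaving $K$, so $|B\setminus K|\le2(m_0+\Lambda)$. Hence each vertex of $A$ lies in at most $|B|+100\le h+O(m_0)\le d/1000$ non-edges of $A$.

\begin{claim}\label{claim:cover}
We have $t\le12$ and $m\le14$, and some set of at most $24$ vertices meets every non-edge of $A$.
\end{claim}
\begin{proof}
Call $v$ \emph{heavy} if $\epsilon(v)>d/3$, and let $n_1$ be the number of heavy vertices in $A$. Suppose that $A$ has seven disjoint non-edges with no heavy endpoint. Choose poor vertices $w_1,w_2,w_3\in X$ adjacent to all $14$ endpoints, and color every vertex of $\overline X$ other than these endpoints. While the rest of $X$ is uncolored, each endpoint has at least $|X|-114-d/3>d/2$ available colors. So we can color the seven pairs to give three repeats to $w_1$ and two to each of $w_2,w_3$. This contradicts Lemma \ref{lem:finish}.

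Thus some set of at most $12+n_1$ vertices meets every non-edge. A vertex with $\beta=2$ is heavy and contributes at least $0.99d$ to $p(A)$ through its edges to $X$. As $m\le t+2$ and $|A|\le1.001d$, equation \eqref{eq:set} gives
\[
\sigma(A)\le1.001(4+t)d-\tfrac13n_1d+\tfrac1{500}(12+n_1)d-1.98td\le4.03d-0.33n_1d .
\]
By Lemma \ref{lem:gap}, $t\le n_1\le12$.
\end{proof}

In particular, $\nu(A)\le24h+O(m_0)$. For $v\in X$, let
\[
p(v)=\sum_{u\in B}(\|u,v\|-1)^+,\qquad\tau(v)=2+m-\epsilon(v)-2\delta(v)-2p(v).
\]
In the sum in \eqref{eq:set}, a vertex $u\in B$ contributes at most $16-\epsilon(u)$, and a vertex of $K\setminus X$ contributes at most $16-\Lambda$. So for every $T\subseteq A$ with $|T|\le4$,
\begin{equation}\label{eq:tau}
\sigma(A)\le-\kappa+O(m_0)-100h+\sum_{v\in X}\tau(v)-\sum_{u\in T}\epsilon(u).
\end{equation}
Let $h'$ be the number of vertices of $X$ that are not poor.

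\begin{claim}\label{claim:T}
For some $T\subseteq A$ with $|T|\le4$, we have $\sum_{v\in X}\tau(v)-\sum_{u\in T}\epsilon(u)\le O(m_0)+48h-h'$.
\end{claim}
\begin{proof}
Call $v\in X$ \emph{regular} if it is adjacent to all other vertices of $A$, has $p(v)\ge t$, and satisfies $\epsilon(v)\ge7$ or $\delta(v)\ge m-t$. By Claim \ref{claim:cover} and \eqref{eq:stuck}, only $O(1)$ vertices of $X$ are not regular, and each of these has $\tau(v)\le16$. Counting the edges at a regular vertex gives
\begin{equation}\label{eq:regular}
\gamma(v)+\|v,\overline A\|=\epsilon(v)+m-\delta(v)-p(v)\ge0 .
\end{equation}
If $v$ is regular and $\epsilon(v)\ge7$ or $\delta(v)\ge3$, then $\tau(v)\le-2$, because $m\le t+2$. Any other regular vertex has $\delta(v)+p(v)\ge m^+$, and so $\tau(v)\le2-|m|-\epsilon(v)$. Hence the regular vertices that are not poor have $\tau(v)\le-1$, and
\[
\sum_{v\in X}\tau(v)\le O(1)-h'+\sum_{v\in P}\tau(v),
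\]
where $P$ is the set of regular vertices with $\tau(v)>0$. If $|m|\ge2$, then $P=\emptyset$. The same holds if $m=-1$, since \eqref{eq:regular} then gives $\epsilon(v)\ge1$. In these cases we take $T=\emptyset$. So let $m\in\{0,1\}$.

\smallskip\noindent\textbf{Case 1:} $A$ has at least $20$ pivots. By \eqref{eq:set} and Lemma \ref{lem:gap},
\[
\sum_{v\in A}x_A(v)=\sum_{v\in A}\epsilon(v)+m|A|+2\nu(A)\le(2+2m)|A|+4\nu(A)+\lambda\mu\le5d .
\]
As $A$ is not exposed, $x_A$ sums to more than $(2-m)d-100$ over some set $T$ of four vertices. Then $\sum_{u\in T}\epsilon(u)\ge(2-m)d-104-2\nu(A)$, while $\sum_{v\in P}\tau(v)\le(2-m)d$.

\smallskip\noindent\textbf{Case 2:} $A$ has fewer than $20$ pivots, and $m=1$. Each $v\in P$ has $\epsilon(v)=0$ and $\tau(v)=1$. If $t=0$, then $\delta(v)\ge1$, so $p(v)=0$ by \eqref{eq:regular}, and $v$ is a pivot. In this case $T=\emptyset$ works. If $t\ge1$, let $T=\{u\}$ with $\beta(u)=2$. Then $\epsilon(u)\ge2(|X|-100)-d\ge d-2h-O(m_0)$, which suffices.

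\smallskip\noindent\textbf{Case 3:} $A$ has fewer than $20$ pivots, and $m=0$. By \eqref{eq:regular}, each $v\in P$ is either a pivot or satisfies $\tau(v)=\epsilon(v)=\gamma(v)+\|v,\overline A\|=1$. If at most two are of the second kind, take $T=\emptyset$. Otherwise let $T=\{b,b'\}$ be a non-edge of $A$, which exists because $|A|=d+1$. Lemma \ref{lem:reduce}(ii) gives $\epsilon(b)+\epsilon(b')\ge d-2h-O(m_0)$, which again suffices.
\end{proof}

Lemma \ref{lem:gap}, inequality \eqref{eq:tau}, and Claim \ref{claim:T} together give
\[
\kappa+h+h'=O(m_0).
\]
Since $m_0=o(d)$, all but $o(d)$ vertices of $A$ are poor. Deleting from $A$ the set in Claim \ref{claim:cover} therefore leaves a typical clique. So $\mu\le m+24\le38$, whence $m_0\le100$ and $\kappa=O(1)$. This contradicts the choice of $\kappa$, and we have proved the following.

\begin{lemma}\label{lem:mu}
Every typical clique of $G$ has at most $d+1-D$ vertices; that is, $\mu=D$.\qed
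\end{lemma}

\section{Discharging}\label{sec:discharging}
\subsection{The counting argument}
Let $r(v)=1+\epsilon(v)+\delta(v)+2\eta(a(v)-1)$. Then $r(v)\le5$ if $v$ is poor, $r(v)\ge4$ if $v$ is not poor, and $r(v)>\Lambda$ if $v$ is not light. Give each poor vertex the charge $c(v)=3$ and each other vertex the charge $c(v)=-r(v)/5$. By \eqref{eq:total},
\[
\sigma(V(G))\le\sum_v(3-r(v))\le\sum_vc(v)-\frac1{20}\sum_vr(v).
\]
A vertex $u$ of weight $1$ satisfies $d\le\delta(u)+\deg(u)\le\sum_vr(v)$. As $\sigma(V(G))>-\lambda D$, the total charge is positive.

Let $\theta=d^{-0.8}$, and let $R$ be an inclusion-minimal set with $\sum_{v\in R}c(v)>\theta\|R,\overline R\|$. Comparing $R$ with $R\setminus Q$ shows that every nonempty $Q\subseteq R$ satisfies
\begin{equation}\label{eq:Q}
\sum_{v\in Q}c(v)+\theta\|Q,R\setminus Q\|>\theta\|Q,\overline R\|.
\end{equation}
Taking $Q=\{v\}$ gives $r(v)\le6d^{0.2}$ for every $v\in R$. In particular, $\deg(v)\le d+6d^{0.2}$, and $\|u,v\|\le6d^{0.2}a(v)$ for all distinct $u,v\in R$.

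A vertex $x\in R$ is \emph{usable} if $\|x,\overline R\|\le d/10$. A \emph{good pair} for a poor vertex $w\in R$ consists of two usable neighbors of $w$ that can be named $x,y$ so that $2\|x,y\|\le\|w,x\|$. We call $w$ \emph{sparse} if it has at least $\sqrt d$ disjoint good pairs. Let $F_0$ be the set of $v\in R$ that have $\epsilon(v)\le d^{0.01}$ and at least $d^{0.95}$ sparse neighbors.

\begin{lemma}\label{lem:order}
The set $R$ has an ordering that begins with $F_0$, in which each $v\notin F_0$ has more than $2\epsilon(v)+d^{0.3}a(v)$ edges to earlier vertices.
\end{lemma}
\begin{proof}
Starting from $F_0$, append vertices for as long as possible, and suppose that a nonempty set $Q\subseteq R$ remains. Each $v\in Q$ has $\theta\|v,R\setminus Q\|\le r(v)/100$. Let $n$ be the number of poor vertices in $Q$, and let $Q'$ be the set of its other vertices. By \eqref{eq:Q}, we have $n>0$ and
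\[
\sum_{v\in Q'}r(v)\le24n,\qquad\|Q,\overline R\|\le4d^{0.8}n .
\]
We discard the poor vertices $w\in Q$ of the following four kinds.
\begin{enumerate}
\item Those with more than $d^{0.85}$ edges to $\overline R$. There are $o(n)$ of these.
\item Those with more than $d^{0.85}$ edges to unusable vertices of $Q$. Since $Q$ has at most $40d^{-0.2}n$ unusable vertices, there are $o(n)$ of these.
\item Those with at least $d/10^5$ edges to vertices of $Q$ that are not light. There are at most $2\cdot10^5\cdot24n/\Lambda<n/20$ of these.
\item The remaining sparse vertices. Each has at least $d/2$ edges into $Q$. On the other hand, each $u\in Q$ has at most $2d^{0.99}r(u)$ edges to sparse vertices, because $u\notin F_0$ and $a(u)\le r(u)$. As $\sum_{u\in Q}r(u)\le29n$, there are $o(n)$ of these.
\end{enumerate}
At least $0.9n$ poor vertices $w$ survive. For each of them, fix a maximal family of disjoint good pairs, and let $X_w$ be the set of usable neighbors of $w$ in $Q$ that lie in none of these pairs. The pairs receive at most $12d^{0.7}$ edges from $w$, so $\|w,X_w\|\ge d-3d^{0.85}$.

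The set $X_w$ contains no good pair, so it is a clique. If some $x\in X_w$ had $\|w,x\|\ge2$, then $x$ would have at least two edges to every other vertex of $X_w$. Then $|X_w|\le0.6d$, and $w$ would have at least $0.3d$ edges to vertices of $X_w$ of weight at least $2$, contrary to (3). Hence $|X_w|\ge d-3d^{0.85}$. By Lemma \ref{lem:mu}, $X_w$ is not typical, so by (3) it has fewer than $d/100$ poor vertices.

Suppose that $u\in X_{w_0}$. If also $u\in X_w$, then both cliques lie in $N(u)\cup\{u\}$, so $w$ has at least $d/2$ neighbors in $X_{w_0}$. At most $4d^{1.85}$ edges leave $X_{w_0}$, so at most $8d^{0.85}$ such vertices $w$ lie outside $X_{w_0}$. Fewer than $d/100$ lie inside it. Thus each vertex belongs to $X_w$ for at most $d/50$ survivors $w$. Counting the pairs $(w,u)$ with $u\in X_w\cap Q'$ gives
\[
0.9n\cdot0.9d\le|Q'|\cdot d/50\le6n\cdot d/50,
\]
a contradiction.
\end{proof}

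\subsection{Completing the coloring}
Fix $\lceil\sqrt d\rceil$ disjoint good pairs for each sparse vertex. Label the vertices of $R$ independently. Each vertex is \emph{reserved} with probability $d^{-0.01}$, each sparse vertex is a \emph{target} with probability $d^{-0.9}$, and no vertex receives both labels. We want the following to hold.
\begin{enumerate}
\item[(a)] Each $v\in R$ has at most $d/20$ edges to reserved vertices and at most $4d^{0.1}$ target neighbors.
\item[(b)] Each $v\in F_0$ has more than $d^{0.01}$ target neighbors.
\item[(c)] For each $v\in R\setminus F_0$, at most half of the edges from $v$ to earlier vertices end at reserved vertices.
\item[(d)] For each sparse vertex, at least $d^{0.4}$ of its fixed pairs consist of reserved vertices.
\end{enumerate}
By the Chernoff bound and the bound on multiplicities in $R$, these conditions fail at a given vertex with probability at most $\exp(-d^{0.04})$. The conditions at $v$ depend only on the labels of its neighbors, so they are independent of the conditions at all but $4d^2$ other vertices. By the local lemma, some labeling satisfies (a)--(d).

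Divide the reserved pairs of each target into three classes of nearly equal size. By (a), each of these pairs intersects at most $8d^{0.1}$ pairs belonging to other targets. Haxell's theorem therefore gives three reserved good pairs for each target, such that all the chosen pairs are disjoint.

Color $\overline R$, which is possible since $G$ is minimal. Then color the chosen pairs one at a time, so that each pair gives a repeat to its target $w$. To see that this can be done, let the pair be $x,y$, where $2\|x,y\|\le j:=\|w,x\|$. By (a) and usability, each of $x,y$ has at most $d/5$ unavailable colors. If some available color of $x$ blocks fewer than $j$ colors at $w$, we use it and color $y$ arbitrarily. Otherwise, fix one edge $wy$. For each available color of $x$, there are $j$ colors of $y$ that create a repeat through this edge, and at least $j/2$ of them do not conflict with $x$. This gives at least $0.4dj$ pairs of colors. Each color of $y$ occurs in at most $j$ of them, so in some pair both colors are available.

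Next, color the remaining non-targets of $R$ in the reverse of the order from Lemma \ref{lem:order}. By (b) and (c), each such vertex $v$ has more than $\epsilon(v)$ edges to uncolored vertices when it is reached, so it has an available color by \eqref{eq:avail}. Finally, each target has three repeats and $\epsilon\le2$, so it can be colored too. We have colored $G$, and this contradiction proves Theorem \ref{thm:second}.\qed

\section{Density of critical graphs}\label{sec:density}
\subsection{Lower bounds}
Fix the constants above, so that Theorem \ref{thm:main} holds for all $d\ge d_0$, and let $C=2\kappa+2d_0$. A $d$-fold cover of a graph gives an instance: identify each list with $[d]$, extend each matching to a bijection, and set all weights to $1$. Extending the matchings creates no new colorings.

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $d=k-1$. If $d<d_0$, the bound follows from the minimum degree. If $G$ is not $d$-colorable, then it is $k$-critical, and Theorem \ref{thm:KY} applies.

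Otherwise, take a $d$-fold cover with no coloring, arising from a list assignment if $G$ is list-critical. By Theorem \ref{thm:main}, some set $S$ has $\rho(S)<0$; choose a maximal one. If $S\ne V(G)$, then $G[S]$ has a coloring in the original cover. Delete from the lists on $\overline S$ the colors that conflict with it in that cover, and apply Theorem \ref{thm:main} to $G-S$. As in \eqref{eq:residual}, we obtain a larger set of negative potential, a contradiction. So $\rho(V(G))<0$, that is, $2|E(G)|>(k-\kappa/d)n$.
\end{proof}

The first statement of Theorem \ref{thm:mad} follows directly. If $d\ge d_0$, then the hypothesis gives $\rho(S)\ge0$ for every $S$, and we apply Theorem \ref{thm:main}. If $d<d_0$, then $\mad(G)<d$, and we color greedily.

\subsection{Upper bounds}
Now let $d=k-1\ge3$ be arbitrary; we may assume that all matchings in covers are perfect. We use a form of the Haj\'os construction to remove parallel edges. To \emph{expand} a vertex $v$, replace it by copies $v^1,\dots,v^j$, distribute its edges among the copies, and join each pair $v^i,v^{i+1}$ completely to a new $K_{d-1}$, called a \emph{link}. Each link, with its extra copy, adds $d$ vertices and increases $2|E|-d|V|$ by $d-2$.

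\begin{lemma}\label{lem:expand}
Expanding a vertex does not change whether a multigraph is correspondence $d$-colorable.
\end{lemma}
\begin{proof}
With identity matchings on the new edges, all copies must receive the same color. So a cover with no coloring lifts to the expansion. Conversely, take any cover of the expansion, and fix a vertex $w$ in each link. If the two copies joined to a link block the same color at $w$, then the link can be colored greedily with $w$ last. This requirement makes the color of each copy a bijective function of the color of $v^1$. It thus defines a cover of the original multigraph, each of whose colorings extends to the expansion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
A \emph{blocker} at $v$ consists of two new vertices, joined to each other by $d-1$ edges and to $v$ by one edge each. A color of $v$ fails to extend to the blocker exactly when the $d-1$ matchings contain a $K_{d-1,d-1}$ on the unblocked colors. So a blocker can exclude any one prescribed color of $v$. It cannot exclude two, as some color would then be matched to $d$ others by $d-1$ matchings.

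Let $M$ consist of a path $v_0v_1\cdots v_N$ whose multiplicities $m_i=\|v_{i-1},v_i\|$ alternate between $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$, with $d-m_1$ blockers at $v_0$ and $d-m_N$ blockers at $v_N$. The path has an uncolorable cover of the kind described in \cite{BKP}. Namely, partition the colors at each $v_i$ into $P_i$ and $Q_i$ with $|Q_{i-1}|=|P_i|=m_i$, join $Q_{i-1}$ completely to $P_i$, and let the blockers exclude $P_0$ and $Q_N$. A coloring would use a color of $Q_i$ at every $v_i$, which is impossible at $v_N$.

On the other hand, in any cover, each $v_i$ retains at least as many colors as its degree in the path after the excluded colors are removed. So $M$ becomes correspondence $d$-colorable if we delete an edge of the path, or split an inner vertex into two vertices of positive degree. Indeed, each component of the path then has a vertex with more colors than its degree, and we color greedily toward that vertex.

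Let $q=\lceil d/2\rceil=\lfloor k/2\rfloor$, $j_1=\lfloor\frac{r+2}2\rfloor$, and $j_2=\lceil\frac{r+2}2\rceil$. By the choice of $r$, we have $j_1j_2\ge q$, while $(j_1-1)j_2<q$ and $j_1(j_2-1)<q$. Expand $v_1,\dots,v_{N-1}$ alternately into $j_1$ and $j_2$ copies, and expand every other vertex into $d$ copies. We can distribute the edges so that the result is a simple graph $G$. By Lemma \ref{lem:expand}, $G$ has a correspondence $k$-critical subgraph $G^*$.

Let $2\le i\le N-2$. Every copy of $v_i$ receives an edge of the path, because any $q$ edges of $K_{j_1,j_2}$ cover all its vertices. Deleting such an edge from $G$ leaves a correspondence $d$-colorable graph, by Lemma \ref{lem:expand}. The same holds if we delete an edge with an end in a link of $v_i$: that link can then be colored last, and the rest of $G$ is an expansion of $M$ with $v_i$ split in two. So $G^*$ contains all these edges. With error terms depending only on $k$, we obtain
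\[
|V(G^*)|=\tfrac N2(rd+2)+O(1),\qquad2|E(G^*)|-d|V(G^*)|=\tfrac N2r(d-2)+O(1).
\]
Letting $N\to\infty$ proves the theorem.
\end{proof}

It remains to prove the second statement of Theorem \ref{thm:mad}. Join two vertices $u,v$ by $d$ edges, and expand $v$ into $d$ copies, each adjacent to $u$. The resulting graph is $d$-colorable, but by Lemma \ref{lem:expand} it is not correspondence $d$-colorable. Let $\xi=d+1-2/d$, and consider $\xi|S|-2\|S\|$ for a vertex set $S$. If $S$ contains $j$ vertices of a link and $i$ of the two copies joined to it, then these $j$ vertices and their edges contribute $j(\xi+1-j-2i)$. This is nonnegative for $i\le1$ and at least $-\xi$ for $i=2$. So $\xi|S|-2\|S\|\ge0$ if $S$ contains no copy of $v$, and $\xi|S|-2\|S\|\ge\min\{\xi,2\xi-2d\}>0$ otherwise. Hence the graph has maximum average degree at most $d+1-2/d$.\qed

\end{document}
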